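\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\xv}{\mathbf x}
\newcommand{\yv}{\mathbf y}
\newcommand{\av}{\mathbf a}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}
\title{Diophantine approximation on Bedford--McMullen carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost no point of a Bedford--McMullen carpet is badly approximable or Dirichlet improvable, for every ergodic measure whose two partial entropies are positive. The result extends to sponges and to weighted approximation. For self-affine measures with equal column weights we prove Khintchine's theorem.
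\end{abstract}
\maketitle

\section{Introduction and Statements}

\subsection{Introduction}
Hill and Velani \cite{HV} modelled the shrinking target problem on Diophantine approximation. For a non-increasing function $\psi>0$ let
\[
W(\psi)=\{\xv\in\R^d:\ \max_i\|qx_i\|<\psi(q)\text{ for infinitely many }q\in\mathbb N\},
\]
where $\|\cdot\|$ is the distance to the nearest integer. By Dani's correspondence \cite{Da}, this is a shrinking target set for a diagonal flow on the space of lattices, and the targets are neighbourhoods of the cusp. Khintchine's theorem says that $W(\psi)$ has zero or full Lebesgue measure according as $\sum\psi(q)^d$ converges or diverges. In particular the badly approximable points, whose orbits avoid a fixed target, form a null set.

Mahler \cite{Ma} asked how well points of the Cantor set can be approximated. For self-similar measures the almost sure answer is now known. Einsiedler, Fishman and Shapira \cite{EFS} showed that the badly approximable numbers are null for every ergodic $\times n$-invariant measure of positive entropy. Simmons and Weiss \cite{SW} treated self-similar measures in all dimensions, and Khalil, L\"uthi and Weiss \cite{KLW} treated weighted approximation on rational self-similar carpets. Khintchine's theorem was proved by Khalil and L\"uthi \cite{KL} in special cases, and by B\'enard, He and Zhang \cite{BHZ1,BHZ2} in general.

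The basic non-conformal fractals are the carpets of Bedford \cite{Be} and McMullen \cite{Mc}. Given integers $M>N\ge2$ and a non-empty set $\mathcal D\subset\{0,\dots,N-1\}\times\{0,\dots,M-1\}$, the carpet is
\[
\Lambda=\Big\{\Big(\sum_{n\ge1}a_nN^{-n},\ \sum_{n\ge1}b_nM^{-n}\Big):\ (a_n,b_n)\in\mathcal D\Big\}.
\]
It is invariant under $T(x,y)=(Nx,My)\bmod 1$. Choosing the digits independently, with probabilities $p_{a,b}>0$, gives a \emph{self-affine measure} on $\Lambda$. We call $\Lambda$ \emph{non-degenerate} if $\mathcal D$ meets at least two columns, and meets some column in at least two elements.

B\'ar\'any and Rams \cite{BR} found the dimension of the shrinking target sets of the map $T$ on every carpet; see \cite{Fr,HHL} for surveys. Less is known about the Diophantine problem. Das, Fishman, Simmons and Urba\'nski \cite{DFSU2} proved, under a non-degeneracy assumption, that the badly approximable points have full dimension in $\Lambda$. Prohaska, Sert and Shi \cite{PSS} proved that the \emph{weighted} badly approximable points are null for self-affine measures, when $M<N^2$ and for a single weight determined by $N$ and $M$. This weight is never the classical one. Measures invariant under a hyperbolic automorphism of the $2$-torus were treated in \cite{EFS} and by Shi \cite{Sh}.

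Here we treat classical approximation on all non-degenerate carpets. As in \cite{EFS,Sh}, the measure need not be self-affine: invariance and an entropy condition suffice.

\subsection{Main theorems}
A \emph{weight} is a vector $w=(w_1,\dots,w_d)$ with positive entries that sum to $1$. A point $\xv\in\R^d$ is \emph{$w$-badly approximable} if
\[
\inf_{q\ge1}\ \max_i\ q^{w_i}\|qx_i\|>0.
\]
It is \emph{$w$-Dirichlet improvable} if there is $\varepsilon<1$ such that, for all large $Q$, some integer $1\le q\le\varepsilon Q$ satisfies $\|qx_i\|\le\varepsilon Q^{-w_i}$ for all $i$. For the classical weight $(1/d,\dots,1/d)$ we omit the prefix. We write $h$ for entropy and $\pi(x,y)=x$.

\begin{theorem}\label{thm:carpet}
Let $M>N\ge2$, and let $\mu$ be an ergodic $T$-invariant probability measure with $0<h(\pi\mu)<h(\mu)$. Then $\mu$-almost every point is neither badly approximable nor Dirichlet improvable. This applies to every self-affine measure on every non-degenerate carpet.
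\end{theorem}

This is a case of the next theorem. Let $d\ge2$, let $N_1,\dots,N_d\ge2$ be integers, and let $T\xv=(N_1x_1,\dots,N_dx_d)\bmod1$. Put
\[
\kappa_i=\frac{1+w_i}{\log N_i}.
\]
We call $w$ \emph{non-resonant} if the $\kappa_i$ are pairwise distinct, and we then number the coordinates so that $\kappa_1>\dots>\kappa_d$. The classical weight is non-resonant exactly when the $N_i$ are distinct. For a $T$-invariant measure $\mu$, let $h_k$ be the entropy of its projection to the first $k$ coordinates, with $h_0=0$.

\begin{theorem}\label{thm:sponge}
Let $w$ be non-resonant, and let $\mu$ be an ergodic $T$-invariant probability measure with
\begin{equation}\label{eq:ent}
0<h_1<h_2<\dots<h_d.
\end{equation}
Then $\mu$-almost every point is neither $w$-badly approximable nor $w$-Dirichlet improvable.
\end{theorem}

Both theorems follow from an equidistribution result, Theorem~\ref{thm:equi}. When all columns have the same mass we obtain the exact zero-one law.

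\begin{theorem}\label{thm:khin}
Let $\mu$ be a self-affine measure on a non-degenerate carpet, with $\sum_bp_{a,b}=1/N$ for every $a\in\{0,\dots,N-1\}$. Then for every non-increasing $\psi$,
\[
\mu(W(\psi))=\begin{cases}0&\text{if }\sum_q\psi(q)^2<\infty,\\ 1&\text{if }\sum_q\psi(q)^2=\infty.\end{cases}
\]
\end{theorem}

We do not prove Khintchine's theorem for unequal column weights, and we do not treat carpets with at most one rectangle in each column.

\section{Symbolic dynamics and lattices}

Until the end of Section~\ref{sec:rig} we assume the hypotheses of Theorem~\ref{thm:sponge}. Let $\av_n=(a_{n,1},\dots,a_{n,d})$, $n\in\Z$, be the two-sided stationary ergodic process of digits of $\mu$. Thus the point $\xv$ with coordinates $x_i=\sum_{n\ge1}a_{n,i}N_i^{-n}$ has law $\mu$, and $h_k$ is the entropy of the first $k$ coordinates of the process.

Let $X=\mathrm{SL}_{d+1}(\R)/\mathrm{SL}_{d+1}(\Z)$ be the space of unimodular lattices, with invariant probability measure $m_X$. We write $e_0,\dots,e_d$ for the standard basis and $E_{ij}$ for the matrix units. Put
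\[
g_t=\diag(e^{-t},e^{w_1t},\dots,e^{w_dt}),\qquad u(\xv)=I+\sum_{i=1}^dx_iE_{i0},\qquad u_i(s)=I+sE_{i0}.
\]

\begin{theorem}\label{thm:equi}
For every $f\in C_c(X)$,
\[
\lim_{R\to\infty}\int\Big|\frac1R\int_0^Rf\big(g_tu(\xv)\Z^{d+1}\big)\,dt-\int f\,dm_X\Big|\,d\mu(\xv)=0 .
\]
\end{theorem}

We do not claim convergence for almost every $\xv$. Write $z_t=g_tu(\xv)\Z^{d+1}$, and let $\nu_R$ be the law of $z_t$ when $t$ is uniform on $[0,R]$ and independent of the digits. The main task is to show that $\nu_R\to m_X$.

Let $n_i(t)=\lfloor\kappa_it\rfloor$. Let $\F_t$ be the $\sigma$-algebra generated by the digits $a_{n,i}$ with $n\le n_i(t)$, and let $\xv^{(t)}$ be the truncation of $\xv$ to these digits. Since $e^{(1+w_i)t}=N_i^{\kappa_it}$, we have
\begin{equation}\label{eq:split}
z_t=u(\xi_t)z_t^\circ,\qquad z_t^\circ=g_tu(\xv^{(t)})\Z^{d+1},\qquad \xi_{t,i}=c_i(t)\sum_{n\ge1}a_{n_i(t)+n,i}N_i^{-n},
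\end{equation}
where $c_i(t)=N_i^{\kappa_it-n_i(t)}\in[1,N_i)$. The lattice $z_t^\circ$ is $\F_t$-measurable, and $\xi_t$ lies in the box $\Omega=\prod_i[0,N_i]$.

\section{Heuristics}

Take $d=2$. At time $t$ the flow has read about $\kappa_1t$ horizontal digits and only $\kappa_2t$ vertical ones. If we resample all digits beyond position $\kappa_1t$, the lattice $z_t$ moves in the direction $u_1$, while the change in the vertical coordinate is still invisible. If we resample only the vertical digits beyond position $\kappa_2t$, it moves in the direction $u_2$. Both operations preserve $\mu$. So every limit of $\nu_R$ is spread out along both directions, and this also prevents escape to the cusp.

Following \cite{EFS}, the invariance of $\mu$ under $T$ gives a second symmetry of the limit, on a $p$-adic extension of $X$. Together with $g_t$ it generates an action of rank two. Because $\kappa_1\ne\kappa_2$, the two directions have independent Lyapunov weights for this action. The high entropy method of Einsiedler and Katok then gives invariance under a unipotent group, and Ratner's theorem identifies the limit. Thus it is the non-conformality of the carpet that makes the argument work.

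Section~\ref{sec:ent} constructs the resampling, Section~\ref{sec:tight} excludes escape of mass, and Section~\ref{sec:rig} identifies the limit. Section~\ref{sec:khin} proves Theorem~\ref{thm:khin} by a separate counting argument. The last two sections contain the remaining proofs and examples.

\section{Entropy and resampling}\label{sec:ent}

Let $\G_i(n)$ be the $\sigma$-algebra generated by all $\av_m$ with $m\le n$, together with all $a_{m,j}$ with $j<i$ and $m\in\Z$. Since $n_j(t)\le n_i(t)$ for $j\ge i$, we have $\F_t\subset\G_i(n_i(t))$.

\begin{lemma}\label{lem:atom}
The conditional law of $(a_{m,i})_{m\ge1}$ given $\G_i(0)$ is almost surely non-atomic.
\end{lemma}

\begin{proof}
Let $\Phi_n$ be the conditional probability, given $\G_i(n)$, of the realised sequence $(a_{m,i})_{m>n}$. Then $\Phi_0$ is at least $\Phi_1$ times the conditional probability of the realised symbol $\av_1$ given $\G_i(0)$. Hence $\Phi_1>0$ implies $\Phi_0>0$ almost surely. By stationarity and ergodicity, $\PP(\Phi_0>0)$ is $0$ or $1$.

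Suppose that it is $1$, so that the conditional laws are purely atomic. Under a purely atomic law the first $L$ symbols have entropy $o(L)$, because finitely many atoms carry almost all of the mass. By dominated convergence,
\[
H(a_{1,i},\dots,a_{L,i}\mid\G_i(0))=o(L).
\]
On the other hand, the Abramov--Rokhlin formula gives
\[
H(\av_1,\dots,\av_L\mid\G_i(0))=L\,H(\av_1\mid\G_i(0))=L(h_d-h_{i-1}).
\]
If we also condition on $a_{1,i},\dots,a_{L,i}$, then the first $i$ coordinates of $\av_1,\dots,\av_L$ are known, and the remaining entropy is at most $L(h_d-h_i)+o(L)$. By the chain rule,
\[
H(a_{1,i},\dots,a_{L,i}\mid\G_i(0))\ge L(h_i-h_{i-1})-o(L).
\]
The two estimates contradict \eqref{eq:ent}.
\end{proof}

Fix $i$ and $t\ge0$. Let $(\av'_n)$ be a conditionally independent copy of $(\av_n)$ given $\G_i(n_i(t))$, and define $\xi_t'$ from it as in \eqref{eq:split}. We call this the \emph{$i$-th resampling at time $t$}. The two processes have the same law. They agree on all digits with $n\le0$, and on all digits that generate $\F_t$.

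\begin{lemma}\label{lem:couple}
For the $i$-th resampling, $\xi'_{t,j}-\xi_{t,j}\to0$ uniformly as $t\to\infty$, for every $j\ne i$. The difference $\xi'_{t,i}-\xi_{t,i}$ has the law of $c_i(t)\zeta_i$, where $\zeta_i$ is a random variable that does not depend on $t$ and is almost surely non-zero.
\end{lemma}

\begin{proof}
For $j<i$ the difference is zero. For $j>i$ it is at most $N_j^{\kappa_jt-n_i(t)}$ in modulus, and $\kappa_j<\kappa_i$. For $j=i$, stationarity gives the stated law, with $\zeta_i=x_i'-x_i$ for the resampling at time $0$. A real number has at most two expansions, so $\zeta_i\ne0$ almost surely by Lemma~\ref{lem:atom}.
\end{proof}

\begin{lemma}\label{lem:plane}
There is a function $\eta$, with $\eta(\delta)\to0$ as $\delta\to0$, that has the following property. For every $\delta>0$, all sufficiently large $t$, and every $\F_t$-measurable random affine function $\phi:\R^d\to\R$ with $\max_i|\partial_i\phi|\ge1$,
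\[
\PP(|\phi(\xi_t)|\le\delta)\le\eta(\delta).
\]
\end{lemma}

\begin{proof}
We may assume that $\max_i|\partial_i\phi|=1$. Let $B_i$ be the event that $|\partial_i\phi|=1$ and $|\phi(\xi_t)|\le\delta$, and let $B'_i$ be the same event for the $i$-th resampling. The function $\phi$ is $\G_i(n_i(t))$-measurable. So conditional independence and the Cauchy--Schwarz inequality give $\PP(B_i)^2\le\PP(B_i\cap B_i')$. By Lemma~\ref{lem:couple}, for large $t$ the event $B_i\cap B_i'$ implies $|\xi'_{t,i}-\xi_{t,i}|\le3\delta$. We can therefore take $\eta(\delta)=\sum_i\PP(|\zeta_i|\le3\delta)^{1/2}$.
\end{proof}

\section{Non-escape of mass}\label{sec:tight}

\begin{prop}\label{prop:tight}
For every $\varepsilon>0$ there is a compact set $X_\varepsilon\subset X$ such that $\nu_R(X_\varepsilon)\ge1-\varepsilon$ for all large $R$.
\end{prop}

\begin{proof}
We use a logarithmic form of the height functions of \cite{EMM,BQ}. A subgroup $\Delta$ of a lattice $z$ is \emph{primitive} if it is the intersection of $z$ with a linear subspace. Let $|\Delta|$ be its covolume in that subspace, so that $|\{0\}|=|z|=1$. It is the norm of the exterior product of a basis of $\Delta$. By \cite[Lemma 5.6]{EMM},
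\begin{equation}\label{eq:sub}
|\Delta\cap\Delta'|\cdot|\Delta\vee\Delta'|\le|\Delta|\cdot|\Delta'|,
\end{equation}
where $\Delta\vee\Delta'$ is the smallest primitive subgroup that contains both.

On each exterior power, $g_L$ changes the logarithm of the norm by at most $L$, and $u(\xi)$ with $\xi\in\Omega$ changes it by at most a constant $C$. Let $w_*=\min_iw_i$, and fix a large $L\ge4C/w_*$. For $\Delta$ of rank $k$ put
\[
f(\Delta)=-\log|\Delta|-3L\,k(d+1-k),\qquad F(z)=\max_{\Delta\subset z}f(\Delta)\ge0,
\]
where the maximum is over all primitive subgroups. By Mahler's criterion the set $\{F<6L\}$ is relatively compact.

Suppose that $\Delta$ and $\Delta'$ have ranks $k\le k'$ and are not nested. Then $\Delta\cap\Delta'$ and $\Delta\vee\Delta'$ have ranks $k-j$ and $k'+j$ for some $j\ge1$. Passing to these ranks lowers the sum of the two terms of the form $k(d+1-k)$ by $2j(k'-k+j)\ge2$. Hence \eqref{eq:sub} gives $f(\Delta)+f(\Delta')\le2F(z)-6L$. So the subgroups with $f(\Delta)>F(z)-3L$ form a chain. We call its members of ranks $1,\dots,d$ \emph{critical}. There are at most $d$ of them.

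Call the time $t$ \emph{good} if every critical subgroup $\Delta$ of $z_t^\circ$ satisfies
\[
|g_Lu(\xi_t)\Delta|\ge e^{w_*L/2}|\Delta|.
\]
To estimate the probability that this fails, represent $\Delta$ by $v\in\bigwedge^k\R^{d+1}$, rescaled so that its largest coordinate has modulus $1$. Then $|v|\le2^{d+1}$. Write $v=v_++v_-\wedge e_0$, where $v_\pm$ involve only $e_1,\dots,e_d$. The part of $u(\xi)v$ that does not involve $e_0$ is $v_++v_-\wedge\sum_i\xi_ie_i$, and $g_L$ expands it by a factor of at least $e^{w_*L}$.

Since $k\le d$, some coordinate of this part is an affine function $\phi(\xi)$ with a coefficient of modulus $1$. We can choose $\phi$ to be $\F_t$-measurable. Failure implies that $|\phi(\xi_t)|\le2^{d+1}e^{-w_*L/2}$. Let $c=1/(2\sum_iN_i)$. If $\max_i|\partial_i\phi|<c$, then $|\phi|\ge1/2$ on $\Omega$, and failure is impossible for large $L$. Otherwise we apply Lemma~\ref{lem:plane} to $\phi/c$. For all large $t$ we obtain
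\[
\PP(t\text{ is not good})\le\eta_L:=d\,\eta\big(2^{d+1}e^{-w_*L/2}/c\big),
\]
and $\eta_L\to0$ as $L\to\infty$.

Suppose that $t$ is good and $F(z_t)\ge4L$. Then $F(z_t^\circ)\ge3L$. Apply $g_Lu(\xi_t)$ to the subgroups of $z_t^\circ$. A critical subgroup then has $f\le F(z_t^\circ)-w_*L/2$. Any other subgroup of rank $1,\dots,d$ has $f\le F(z_t^\circ)-3L+L+C$. The two trivial subgroups have $f=0$. Therefore
\[
F(z_{t+L})\le F(z_t^\circ)-w_*L/2\le F(z_t)-w_*L/4.
\]
In all cases $|F(z_{t+L})-F(z_t)|\le L$. So the function $\widetilde F=\max\{F-5L,0\}$ satisfies
\[
\widetilde F(z_{t+L})-\widetilde F(z_t)\le-\frac{w_*L}4\,\mathbf 1\{F(z_t)\ge6L\}+2L\,\mathbf 1\{t\text{ is not good}\}.
\]
Take expectations and integrate over $t\in[0,R]$. The left side telescopes, and it is bounded below independently of $R$. Hence $\limsup_R\nu_R(F\ge6L)\le8\eta_L/w_*$, which is less than $\varepsilon$ for large $L$.
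\end{proof}

\section{Rigidity}\label{sec:rig}

\subsection{A second symmetry}
Let $S$ be the set of primes that divide $N_1\cdots N_d$, and put
\[
G_S=\PGL_{d+1}(\R)\times\prod_{p\in S}\PGL_{d+1}(\mathbb Q_p),\qquad \Gamma=\PGL_{d+1}(\Z[1/S]),\qquad X_S=G_S/\Gamma,
\]
with $\Gamma$ embedded diagonally. The quotient of $X_S$ by the compact group $K_S=\prod_p\PGL_{d+1}(\Z_p)$ is $X$. The projection $X_S\to X$ is proper and commutes with the real factor. We regard $g_t$ and $u_i(s)$ as elements of the real factor.

Let $\gamma_0=\diag(1,N_1,\dots,N_d)\in\Gamma$. Let $\gamma\in G_S$ have the same real component as $\gamma_0$, and let its $p$-adic component be obtained by replacing each $N_i$ by the largest power of $p$ that divides it. Then $\gamma_0\gamma^{-1}$ lies in the compact group $D_S$ of diagonal elements of $K_S$. Put
\[
A=\{g_n\gamma^k:\ (n,k)\in\Z^2\}.
\]

Call a probability measure $\nu$ on $X_S$ or $X$ \emph{mobile} if for every $i$ there is a random pair $(z,s)$, with $s\neq0$, such that both $z$ and $u_i(s)z$ have law $\nu$. In that case, for every set $E$ of full measure, every $i$ and almost every $z$, there is $s\ne0$ with $u_i(s)z\in E$.

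\begin{prop}\label{prop:lift}
Every limit point of $\nu_R$ as $R\to\infty$ is the projection of an $A$-invariant probability measure on $X_S$, almost all of whose $A$-ergodic components are mobile.
\end{prop}

\begin{proof}
Define $\yv_p\in\Z_p^d$ as follows. If $p\mid N_i$, let $y_{p,i}=-\sum_{n\le0}a_{n,i}N_i^{-n}$. If $p\nmid N_i$, let $y_{p,i}$ be uniform on $\Z_p$ and independent of everything else. Let $\delta$ be an independent uniform element of $D_S$, and put
\[
\hat z=\delta\cdot\big(u(\xv),(u(\yv_p))_{p\in S}\big)\Gamma .
\]
Then $g_t\hat z$ projects to $z_t$.

Since $\gamma_0$ and $u(\av_1)$ belong to $\Gamma$, applying $\gamma_0$ replaces $x_i$ by $N_ix_i-a_{1,i}$ and $y_{p,i}$ by $N_iy_{p,i}-a_{1,i}$. This shifts the digit sequence, and acts on the uniform coordinates by maps that preserve Haar measure. So the law of $\hat z$ is invariant under $\gamma_0$. It is invariant under $D_S$, and hence under $\gamma$.

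Let $t$ be uniform on $[0,R]$. By Proposition~\ref{prop:tight} we can pass to a subsequence along which the law of $g_t\hat z$ converges to a probability measure $\bar\nu$. This measure is $A$-invariant.

Construct $\hat z'$ from the $i$-th resampling at time $t$, keeping $\delta$ and the uniform coordinates unchanged. The digits with $n\le0$ are also unchanged. So $\hat z'$ has the same law as $\hat z$, and $g_t\hat z'=u(\xi'_t-\xi_t)g_t\hat z$. Along a further subsequence, the pair $(g_t\hat z,\xi_t'-\xi_t)$ converges in law. By Lemma~\ref{lem:couple}, the limit gives a pair $(z,s)$, with $s\ne0$, such that $z$ and $u_i(s)z$ both have law $\bar\nu$.

These two points are asymptotic under $g_{-n}$, so they have the same backward Birkhoff averages for functions in $C_c(X_S)$. Hence almost surely they lie in the same $g_1$-ergodic component of $\bar\nu$, and therefore in the same $A$-ergodic component. Conditioning $(z,s)$ on this component proves the proposition.
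\end{proof}

\subsection{Unipotent invariance}
The Lyapunov weights of $A$ are linear functions of $(n,k)$. The real matrix $E_{ij}$ has weight $\alpha_i-\alpha_j$, where
\[
\alpha_0=0,\qquad \alpha_i(n,k)=(1+w_i)n+k\log N_i .
\]
Non-resonance says that $\alpha_1,\dots,\alpha_d$ are pairwise linearly independent. The weights of the $p$-adic root spaces are multiples of $k$.

A \emph{coarse Lyapunov subgroup} is the unipotent subgroup of $G_S$ generated by all root groups whose weights are positive multiples of a given non-zero weight. Those that are contracted by $g_1$ or by $g_{-1}$ lie in the real factor. The adjoint action of $A$ is diagonal, with positive eigenvalues at the real place and with powers of $p$ as eigenvalues at $p$. So the following results of Einsiedler and Katok \cite{EK} apply; see also \cite[Sections 6--9]{EL}.

\begin{theorem}\label{thm:EK}
Let $\nu$ be an $A$-invariant and ergodic probability measure on $X_S$. For a coarse Lyapunov subgroup $V$, let $P_z^V\subset V$ be the support of the leafwise measure of $\nu$ along $V$ at $z$.
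\begin{enumerate}
\item[(a)] There is a set $E$ of full measure such that $v\in P_z^V$ whenever $v\in V$ and $z,vz\in E$. A one-parameter subgroup of $V$ that preserves $\nu$ is contained in $P_z^V$ for almost every $z$.
\item[(b)] An element $a\in A$ has positive entropy if and only if it contracts some $V$ for which $P_z^V\ne\{e\}$ almost everywhere.
\item[(c)] If $V$ and $V'$ have linearly independent weights, then for almost every $z$ the measure $\nu$ is invariant under $vv'v^{-1}v'^{-1}$ for all $v\in P_z^V$ and $v'\in P_z^{V'}$.
\end{enumerate}
\end{theorem}

Part (a) consists of basic properties of leafwise measures. Part (b) follows from the entropy formula and the product structure. Part (c) is the high entropy theorem.

Let $\mathfrak u$ be the real span of $E_{10},\dots,E_{d0}$.

\begin{lemma}\label{lem:bracket}
Let $Y\notin\mathfrak u$ be a real matrix in the Lie algebra of the coarse Lyapunov subgroup of a weight $\beta$. Then there is $i\ge1$ such that $\alpha_i$ and $\beta$ are linearly independent and $[Y,E_{i0}]\ne0$.
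\end{lemma}

\begin{proof}
The matrix $Y$ has an entry $Y_{kl}\ne0$ with $l\ge1$ and $k\ne l$, and $\beta$ is proportional to $\alpha_k-\alpha_l$. If $k\ge1$, take $i=l$. Then the $(k,0)$ entry of $[Y,E_{i0}]$ is $Y_{kl}$. If $k=0$, take any $i\ge1$ different from $l$, which is possible because $d\ge2$. Then the $(i,l)$ entry is $-Y_{0l}$. In both cases the independence follows from the pairwise independence of $\alpha_1,\dots,\alpha_d$.
\end{proof}

\begin{prop}\label{prop:unip}
A mobile, $A$-invariant and ergodic probability measure $\nu$ on $X_S$ is invariant under $u_i(\R)$ for some $i$.
\end{prop}

\begin{proof}
Let $V_i$ be the coarse Lyapunov subgroup that contains $u_i(\R)$. By mobility and Theorem~\ref{thm:EK}(a), for almost every $z$ and every $i$,
\begin{equation}\label{eq:supp}
u_i(s)\in P_z^{V_i}\quad\text{for some }s\ne0 .
\end{equation}
Let $H$ be the stabiliser of $\nu$ in the real factor. It is closed and normalised by $A$. So its Lie algebra $\mathfrak h$ is spanned by weight vectors.

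We first show that $\mathfrak h$ contains a vector of non-zero weight. By \eqref{eq:supp} and Theorem~\ref{thm:EK}(b), $g_{-1}$ has positive entropy. Hence so has $g_1$, and there is a coarse Lyapunov subgroup $V$, contracted by $g_1$, with $P_z^V\ne\{e\}$ almost everywhere. Fix a typical $z$, and take $v=\exp Y\in P_z^V$ with $Y\ne0$. The matrix $Y$ is real, and $Y\notin\mathfrak u$ because $g_1$ expands $\mathfrak u$.

Choose $i$ by Lemma~\ref{lem:bracket} and $s$ by \eqref{eq:supp}. The commutator $v_1$ of $v$ and $u_i(s)$ is non-trivial, and it belongs to $H$ by Theorem~\ref{thm:EK}(c). The two weights are independent, so some $a\in A$ contracts both $V$ and $V_i$. The elements $a^nv_1a^{-n}\in H$ are non-trivial and tend to $e$ inside the real stable subgroup of $a$. Thus $H$ meets that subgroup in a closed non-discrete group. The Lie algebra of this group is non-zero and $A$-invariant, so it contains a vector of non-zero weight.

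Now choose a non-zero weight vector $Y\in\mathfrak h$, of weight $\beta\ne0$, with $\beta(1,0)$ as large as possible. Suppose that $Y\notin\mathfrak u$, and choose $i$ by Lemma~\ref{lem:bracket}. By Theorem~\ref{thm:EK}(a),(c) and \eqref{eq:supp}, there is $s\ne0$ such that $H$ contains the commutator of $u_i(s)$ with $\exp(rY)$ for every $r\in\R$. Hence
\[
\Ad(u_i(s))Y=Y+s[E_{i0},Y]+\tfrac{s^2}2[E_{i0},[E_{i0},Y]]\in\mathfrak h .
\]
The three terms have different weights, so $[E_{i0},Y]\in\mathfrak h$. This vector is non-zero, and its weight $\beta+\alpha_i$ is non-zero and larger than $\beta$ at $(1,0)$. This contradicts the choice of $Y$. So $Y\in\mathfrak u$, and since the $\alpha_i$ are distinct, $Y$ is a multiple of a single $E_{i0}$.
\end{proof}

\subsection{Identification of the limit}
We use Ratner's theorem \cite{Ra} for the group $U=u_i(\R)$. For every $z\in X$ there is a closed connected subgroup $L_z\supset U$ such that $\overline{Uz}=L_zz$. This orbit carries an $L_z$-invariant probability measure, and $Uz$ is equidistributed with respect to it. The recurrence argument below is of a standard type; compare \cite{MT}.

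\begin{prop}\label{prop:haar}
A mobile probability measure $\nu$ on $X$ that is invariant under $g_1$ and $U$ equals $m_X$.
\end{prop}

\begin{proof}
Let $\omega(z)\in\bigwedge^*\mathfrak{sl}_{d+1}(\R)$ span the top exterior power of the Lie algebra of $L_z$. Normalise it so that the corresponding volume of $L_zz$ is $1$. This defines a Borel function $\omega$ up to sign. If $c$ normalises $U$, then $\omega(cz)=\pm c\,\omega(z)$, where $c$ acts through the adjoint representation.

By Poincar\'e recurrence, for almost every $z$ the vectors $g_n\omega(z)$ stay bounded along a sequence $n\to\infty$ and along a sequence $n\to-\infty$. As $g_t$ is diagonalisable with positive eigenvalues, $\omega(z)$ is fixed by $g_t$.

Each $u_j(s)$ commutes with $U$. So by mobility, for almost every $z$ and every $j$, there is $s\ne0$ such that $u_j(s)\omega(z)$ is also fixed by $g_t$. But $u_j(s)\omega(z)-\omega(z)$ lies in the sum of the eigenspaces expanded by $g_1$. Hence it is zero, and $E_{j0}$ annihilates $\omega(z)$ for every $j$.

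Decompose $\omega(z)$ into joint eigenvectors of the diagonal matrices. Each component is annihilated by every $E_{j0}$. By the representation theory of $\mathfrak{sl}_2$, its eigenvalue for $H_j=E_{jj}-E_{00}$ is non-negative. The generator of $g_t$ is $\sum_jw_jH_j$, and it annihilates the component. All $w_j$ are positive, so all these eigenvalues vanish, and the component is annihilated by every $E_{0j}$ as well.

The matrices $E_{j0}$ and $E_{0j}$ generate $\mathfrak{sl}_{d+1}(\R)$. Hence the Lie algebra of $L_z$ is a non-zero ideal, and $L_z=\mathrm{SL}_{d+1}(\R)$. So the $U$-orbit of $\nu$-almost every point is equidistributed with respect to $m_X$. Since $\nu$ is $U$-invariant, $\nu=m_X$.
\end{proof}

\section{The zero-one law}\label{sec:khin}

In this section we prove Theorem~\ref{thm:khin}. At the scale of approximation, $\mu$ consists of horizontal segments carrying Lebesgue measure, and we count the rational points near a typical segment. Discarding atypical pieces before counting is an idea used for manifolds by Beresnevich and Yang \cite{BY}. The divergence part follows the ubiquity method \cite{BDV}.

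Let $\tau=\log M/\log N$ and $\sigma=(1-1/\tau)/4$. By \cite{KP}, the measure $\mu$ is exact dimensional, of dimension $1+(h(\mu)-\log N)/\log M>1$. By \cite{DFSU1}, every exact dimensional measure on $\R^2$ of dimension greater than $1$ is strongly extremal. This means that for almost every $(x,y)$ and every $\varepsilon>0$ we have $q^{1+\varepsilon}\|qx\|\,\|qy\|\ge1$ for all large $q$. Therefore the sets
\[
Z_K=\{(x,y):\ q^{1+\sigma/100}\|qx\|\,\|qy\|\ge1/K\text{ for all }q\ge1\}
\]
increase to a set of full measure.

\begin{lemma}\label{lem:count}
There is an absolute constant $C_0$ such that the following holds for every $K$ and all $Q\ge Q_0(K)$. Let $(x,y)\in Z_K$, $0<A_0\le2Q$ and $0<A_1,A_2<1$, and suppose that $V=A_0A_1A_2\ge Q^{\sigma/3}$. Then at most $C_0V$ integer vectors $(q,p_1,p_2)$ satisfy
\[
|q|\le A_0,\qquad|qx-p_1|\le A_1,\qquad|qy-p_2|\le A_2 .
\]
\end{lemma}

\begin{proof}
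Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of this box. If $\lambda_1\le1$, then a vector that attains $\lambda_1$ has $q\ne0$, and so $\lambda_1^3V\ge(2Q)^{-\sigma/100}/K$. In either case $\lambda_1^3V\ge Q^{-\sigma/50}$ for large $Q$. Minkowski's second theorem gives $1/6\le\lambda_1\lambda_2\lambda_3V\le1$. Hence $\lambda_3\le V^{-1/3}Q^{\sigma/75}\le1$. The number of integer vectors is $O(\prod_i(1+1/\lambda_i))=O(V)$.
\end{proof}

For $Q=2^j$ put
\[
\psi_j=\psi(Q),\qquad\theta_j=Q\psi_j^2,\qquad r_j=\psi_j/Q,\qquad\rho_j=r_j/\theta_j=\frac1{Q^2\psi_j}.
\]
The series $\sum\psi(q)^2$ and $\sum\theta_j$ converge or diverge together. We will use only large indices with $j^{-2}\le\theta_j\le1$. For these, $r_j$ and $\rho_j$ are both $Q^{-3/2+o(1)}$.

Let $m_j$ be the least integer with $M^{-m_j}\le r_j/4$, and let $n_j$ be the least integer with $\ell_j:=N^{-n_j}\le Q^{-3/2+\sigma}$. Both are non-decreasing in $j$. Since $N^{-m_j}=Q^{-3/(2\tau)+o(1)}$, we have $m_j\le n_j$ for large $j$. A \emph{$j$-cell} is an event that specifies the digits $b_n$ for $n\le m_j$ and $a_n$ for $n\le n_j$. Conditionally on a $j$-cell, $x$ is uniform on an interval of length $\ell_j$, and $y$ lies in an interval of length at most $r_j/4$.

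\subsection{Convergence}
Replacing $\psi(q)$ by $\max\{\psi(q),q^{-1/2}/\log_2q\}$ for $q\ge2$, we may assume that $j^{-2}\le\theta_j\le1$ for all large $j$. Consider a $j$-cell that contains a point $(x_0,y_0)\in Z_K$. Suppose that a point $(x,y)$ of the cell satisfies $|qx-p_1|<\psi_j$ and $|qy-p_2|<\psi_j$, with $Q\le q<2Q$. Then
\[
|qx_0-p_1|\le3Q\ell_j,\qquad|qy_0-p_2|\le2\psi_j .
\]
By Lemma~\ref{lem:count} there are at most $12C_0Q^2\ell_j\psi_j$ such vectors. Each confines $x$ to an interval of length $2r_j$. So the conditional probability that such a vector exists is at most $24C_0\theta_j$. By the Borel--Cantelli lemma, $\mu(W(\psi)\cap Z_K)=0$ for every $K$.

\subsection{Divergence}
Replacing $\psi(q)$ by $\min\{\psi(q),q^{-1/2}\}$ and discarding the indices with $\theta_j<j^{-2}$, we keep $\sum\theta_j=\infty$. Fix a cylinder $\mathcal C$ of positive probability, and choose $K$ with $\PP(Z_K\mid\mathcal C)\ge3/4$. Call a $j$-cell \emph{good} if $Z_K$ has conditional probability at least $1/2$ in it. For large $j$, the good cells fill at least half of $\mathcal C$.

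Fix a good $j$-cell and a point $(x_0,y_0)\in Z_K$ in it. By Minkowski's theorem, each point $(x,y)$ of the cell has an integer vector with
\[
1\le q\le Q,\qquad|qx-p_1|\le2Q\rho_j,\qquad|qy-p_2|\le\psi_j/2 .
\]
Then $|qy'-p_2|<\psi_j$ for every point $(x',y')$ of the cell. If $(x,y)\in Z_K$, then $q/Q\ge q^{-\sigma/100}/K$, and so $q\ge Q^{1-\sigma/4}$ for large $j$.

Let $Q'\in[Q^{1-\sigma/4},Q]$ be a power of $2$. The vectors that occur with $Q'/2<q\le Q'$ satisfy $|qx_0-p_1|\le2Q'\ell_j$ and $|qy_0-p_2|\le\psi_j$. Since $Q'^2\ell_j\psi_j\ge Q^{\sigma/2+o(1)}$, Lemma~\ref{lem:count} shows that there are at most $2C_0Q'^2\ell_j\psi_j$ of them. Each confines $x$ to an interval of length $8Q\rho_j/Q'$. Together they account for conditional probability at most $16C_0Q'/Q$.

Let $c$ be a negative power of $2$ with $32C_0c\le1/4$. Summing over $Q'\le cQ$, we find that with conditional probability at least $1/4$ the point has such a vector with $cQ<q\le Q$. Then $|x-p_1/q|\le2\rho_j/c$. Take a maximal $\rho_j$-separated set of these fractions $p_1/q$, and remove those whose $\rho_j$-neighbourhood is not contained in the $x$-interval of the cell. Only boundedly many are removed, while $\ell_j/\rho_j\to\infty$. So the remaining set $P$ satisfies
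\[
c_1\ell_j/\rho_j\le\#P\le\ell_j/\rho_j,
\]
with an absolute constant $c_1>0$.

Let $E_j$ be the event that the $j$-cell is good and that $x$ is within $r_j/2$ of its set $P$. On $E_j$ we have $\max\{\|qx\|,\|qy\|\}<\psi_j\le\psi(q)$ for some $q\in(cQ,Q]$. So $\limsup E_j\subset W(\psi)$. Moreover,
\[
c_1\theta_j/2\le\PP(E_j\mid\mathcal C)\le\theta_j .
\]

Let $j<k$, and fix a $k$-cell inside a good $j$-cell with set $P$. Each interval of $E_k$ has length $r_k=\theta_k\rho_k$. The concentric intervals of length $\rho_k$ are disjoint and lie in the $x$-interval of the $k$-cell. If an interval of $E_k$ meets $E_j$, then its enlargement lies within $r_j/2+\rho_k$ of $P$. Averaging over the cells, and using $r_k/r_j\le2^{j-k}$, we get
\[
\PP(E_j\cap E_k\mid\mathcal C)\le\theta_k\,\frac{r_j+2\rho_k}{\rho_j}=\theta_j\theta_k+2\theta_j\frac{r_k}{r_j}\le\theta_j\theta_k+2^{1+j-k}\theta_j .
\]
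The Kochen--Stone lemma now gives $\PP(W(\psi)\mid\mathcal C)\ge c_1^2/4$. This bound does not depend on $\mathcal C$, so L\'evy's zero-one law gives $\mu(W(\psi))=1$. Theorem~\ref{thm:khin} is proved.

\section{Remaining proofs}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Consider a limit point of $\nu_R$ and its lift from Proposition~\ref{prop:lift}. By Proposition~\ref{prop:unip}, almost every ergodic component of the lift is invariant under some $u_i(\R)$. Its projection to $X$ is mobile, and invariant under $g_1$ and $u_i(\R)$. By Proposition~\ref{prop:haar} this projection is $m_X$. Hence $\nu_R\to m_X$ as probability measures.

Let $f_0=f-\int f\,dm_X$ and $f_L=\frac1L\int_0^Lf_0\circ g_s\,ds$. Then
\[
\Big|\frac1R\int_0^Rf_0(z_t)\,dt\Big|\le\frac1R\int_0^R|f_L(z_t)|\,dt+\frac{2L\sup|f_0|}R .
\]
The function $|f_L|$ is bounded and continuous, so the expectation of the right side tends to $\int|f_L|\,dm_X$. By the ergodicity of $g_t$, this tends to $0$ as $L\to\infty$.
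\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sponge}]
By Theorem~\ref{thm:equi} and a diagonal argument, there is a sequence $R_j\to\infty$ along which almost every orbit $(z_t)$ is equidistributed. So almost every orbit visits every non-empty open set at arbitrarily large times. The vectors of $z_t$ are
\[
\big(e^{-t}q,\ e^{w_1t}(qx_1+p_1),\ \dots,\ e^{w_dt}(qx_d+p_d)\big),\qquad q,p_1,\dots,p_d\in\Z .
\]
Let $0<\varepsilon<1$. A non-zero vector in $(-\varepsilon,\varepsilon)^{d+1}$ has $q\neq0$ and $|q|^{w_i}\|qx_i\|<\varepsilon$ for all $i$. The lattices that have such a vector form a non-empty open set, so $\xv$ is not $w$-badly approximable.

The lattices with no non-zero vector in $[-\varepsilon,\varepsilon]^{d+1}$ also form an open set, and it contains $\Z^{d+1}$. If $z_t$ lies in this set, then the Dirichlet inequalities with $Q=e^t$ have no solution. So $\xv$ is not $w$-Dirichlet improvable.
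\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:carpet}]
Apply Theorem~\ref{thm:sponge} with $w=(1/2,1/2)$. Here $\kappa_1>\kappa_2$ because $N<M$. For a self-affine measure, $h(\pi\mu)$ is the entropy of the column weights, and $h(\mu)-h(\pi\mu)$ is the mean entropy of the distributions inside the columns. Both are positive on a non-degenerate carpet.
\end{proof}

\section{Examples}

\subsection{McMullen's carpet}
Let $N=2$, $M=3$ and $\mathcal D=\{(0,0),(0,2),(1,1)\}$. By Theorem~\ref{thm:carpet}, the badly approximable points are null for the measure of maximal dimension and for the measure of maximal entropy. The self-affine measure with probabilities $(1/4,1/4,1/2)$ satisfies Khintchine's theorem, by Theorem~\ref{thm:khin}.

\subsection{All weights}
Suppose that $\mathcal D$ has two elements in some column and two elements in some row. Then every self-affine measure satisfies \eqref{eq:ent} for both orderings of the coordinates. A resonant weight exists only if $M<N^2$, and it is given by
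\[
w_1=\frac{2\log N-\log M}{\log N+\log M}.
\]
This is exactly the weight treated in \cite{PSS}. Together with that result, Theorem~\ref{thm:sponge} shows that the $w$-badly approximable points are null for \emph{every} weight $w$.

\subsection{The Sierpi\'nski carpet}
If $N_1=N_2$, then every weight other than $(1/2,1/2)$ is non-resonant. For these weights, Theorem~\ref{thm:sponge} extends the nullity of the weighted badly approximable points from the Bernoulli measures of \cite{KLW} to all ergodic measures that satisfy \eqref{eq:ent}.

\subsection{The entropy assumption}
Neither inequality in Theorem~\ref{thm:carpet} can be omitted. Lebesgue measure on $[0,1]\times\{0\}$ has $0<h(\pi\mu)=h(\mu)$, and Lebesgue measure on $\{0\}\times[0,1]$ has $0=h(\pi\mu)<h(\mu)$. By Dirichlet's theorem in one variable, every point of these two segments is Dirichlet improvable.

\end{document}
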